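\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}

\begin{document}

\title[Nonpositive curvature and products of curves]
{On nonpositively curved varieties whose universal cover is a product of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A compact complex surface uniformized by the bidisk has $K^2=8\chi>0$. In contrast with the Miyaoka--Yau equality $K^2=9\chi$, this relation does not determine the universal cover. We prove that it does as soon as the surface has the homotopy type of a closed Riemannian manifold of nonpositive sectional curvature. This characterizes bidisk quotients by their Chern numbers and a curvature condition which does not involve the complex structure.

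In any dimension we characterize the compact K\"ahler manifolds uniformized by the polydisk. The numerical condition is then replaced by the existence, on the universal cover, of square integrable holomorphic sections of $K^t$ for $t$ arbitrarily close to $1/2$. The main step is a vanishing theorem for such sections in the presence of a factor of rank one.
\end{abstract}
\maketitle

\section{Introduction}

The universal cover of a compact curve can be read off from the sign of its Euler number. In dimension two, the model for a result of this kind is the following theorem (\cite{Yau}, \cite{Miy}).

\begin{teo}[Miyaoka--Yau]
A compact complex surface $X$ is uniformized by the ball if and only if $K_X^2=9\chi(X)>0$ and $P_2(X)>0$.
\end{teo}

The other bounded symmetric domain of dimension two is the bidisk $\HH\times\HH$. Its compact quotients satisfy $K_X^2=8\chi(X)$, that is, their signature $\sigma(X)=K_X^2-8\chi(X)$ vanishes. Here the converse is false. Moishezon and Teicher \cite{MT} found simply connected surfaces of general type with $\sigma=0$. There are also counterexamples with $\chi=1$ \cite{PRR}, and even with $p_g=0$ \cite{Sz}.

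Some hypothesis must therefore be added. Yau \cite{Yau93} and Beauville \cite{Bea} use a splitting of the tangent bundle. Catanese and Franciosi \cite{CF} use a semispecial tensor, and obtain necessary and sufficient conditions for uniformization by the polydisk $\HH^n$ when $n\le3$; this was extended to all $n$ in \cite{CD}. In these criteria the product structure is already present infinitesimally in the hypothesis. Leung \cite{Leu} and Kotschick \cite{Kot} assume instead that the surface with reversed orientation has a nonzero Seiberg--Witten invariant.

We show that the following condition on the homotopy type, which is obviously necessary, is enough.

\begin{df}
A compact complex manifold is of {\bf nonpositive type} if it is homotopy equivalent to a closed Riemannian manifold of nonpositive sectional curvature.
\end{df}

No relation is required between the metric and the complex structure.

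\begin{teo}\label{bidisk}
A compact complex surface $X$ has universal cover $\HH\times\HH$ if and only if
\begin{enumerate}
\item $K_X^2=8\chi(X)>0$;
\item $X$ is of nonpositive type.
\end{enumerate}
\end{teo}

For instance, a fake quadric is a quotient of the bidisk exactly when its underlying $4$-manifold has a Riemannian metric of nonpositive curvature. Ball quotients, abelian surfaces and the examples quoted above show that no part of the hypotheses can be omitted. Theorem \ref{bidisk} is the main case of the equality statement in the next result.

\begin{teo}\label{surfaces}
Let $X$ be a compact complex surface of nonpositive type. Then $K_X^2\ge8\chi(X)$, and equality holds if and only if the universal cover of $X$ is a product of two curves.
\end{teo}

If the nonpositively curved metric is a K\"ahler metric on $X$, the inequality holds pointwise for the Chern forms. This is the basis of Zheng's rigidity theorems \cite{Zh}, the earlier work closest to ours. For a general Riemannian metric there is no pointwise inequality, since the curvature hypothesis does not see the orientation.

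Recall that a nonpositively curved manifold has {\em rank one} if some geodesic carries no nonzero perpendicular parallel Jacobi field. This holds as soon as the curvature is negative at one point.

\begin{cor}\label{rankone}
A compact complex surface homotopy equivalent to a closed nonpositively curved manifold of rank one has strictly positive signature. Hence a closed $4$-manifold of rank one and signature zero has no complex structure.
\end{cor}

We turn to higher dimensions. If $X$ is aspherical, the real powers $K^t$ of the canonical bundle are defined on the universal cover $\tilde X$ (see \S\ref{powers}). Let $H^0_{(2)}(K^t)$ be the space of their square integrable holomorphic sections.

\begin{df}
An aspherical compact complex manifold is {\bf critical} if $H^0_{(2)}(K^{t_k})\ne0$ for some sequence $t_k\to1/2$.
\end{df}

By the $L^2$ index theorem, an aspherical surface with $K_X^2=8\chi(X)>0$ is critical. The following theorem thus extends Theorem \ref{bidisk}.

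\begin{teo}\label{polydisk}
A compact K\"ahler manifold $X$ of dimension $n$ has universal cover $\HH^n$ if and only if
\begin{enumerate}
\item $X$ is of nonpositive type and has nonzero Euler number;
\item $X$ is critical.
\end{enumerate}
\end{teo}

All these statements follow from known rigidity theorems together with the next result, in which $X$ need not be K\"ahler.

\begin{teo}\label{gap}
Let $X$ be a compact complex manifold homotopy equivalent to $M\times N$. Assume that $M$ is a closed nonpositively curved manifold of rank one and real dimension at least $3$, and that $N$ is a closed smooth aspherical manifold, possibly a point. Then $X$ is not critical.
\end{teo}

Here is the idea of the proof. A critical manifold carries a measure on the space of holomorphic sections of $K^{1/2}$, for which $|s|^2$ behaves like a Poisson kernel. The product of two independent sections is a holomorphic $n$-form, so it is closed and has nonzero cup product with its conjugate. We then deform the forms along geodesics of $\tilde M$ and show that this cup product is zero. The difficulty is that $\tilde M$ may contain many flats, along which the deformation contracts nothing and on which the measure might concentrate. That situation needs a separate argument, case (b) of Section \ref{proofgap}.

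Several ingredients are borrowed. The index theorem for real powers of a line bundle is Gromov's \cite{Gr}. Primitives of linear growth were used in nonpositive curvature by Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ}. Our measure is modelled on those of Patterson and Sullivan \cite{Su}, and we estimate it by the mass transport principle \cite{BLPS}. Measuring hyperbolicity by an integral along geodesics is familiar from \cite{BCFT}.

Our method uses the curvature in an essential way, and leaves the following open.

\medskip
{\bf Question.} {\em Is every aspherical surface with $K_X^2=8\chi(X)>0$ uniformized by the bidisk?}
\medskip

The related problem of the sign of $\sigma$ for aspherical surfaces is raised in \cite{ADL}.

\section{Preliminaries and remarks}

\subsection{Notation}
$X$ is a connected compact complex manifold of dimension $n$ with a Hermitian metric, and $\Ga=\pi_1(X)$. We write $\chi(X)=\chi(\mathcal O_X)$, and $e(X)$ for the Euler number. The letter $C$ denotes a positive constant which may change from line to line.

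\subsection{Real powers of the canonical bundle}\label{powers}
Let $X$ be aspherical. Choose a smooth section $\varepsilon$ of $K_{\tilde X}$ of norm one, and write $\bar\partial\varepsilon=b\otimes\varepsilon$. A {\em holomorphic section of $K^t$} is a function $s$ on $\tilde X$ such that
\[ \bar\partial s+t\,b\,s=0 .\]
Locally $b=\bar\partial\varphi$, and the equation says that $e^{t\varphi}s$ is holomorphic. So the identity theorem holds for these functions. So do the mean value inequality and Montel's theorem, uniformly for $t\in[0,1]$.

For $\ga\in\Ga$ choose a real function $\theta_\ga$ with $\ga_*\varepsilon=e^{i\theta_\ga}\varepsilon$, and set
\[ \ga s=e^{it\theta_\ga}\,s\circ\ga^{-1}. \]
This defines an action on holomorphic sections of $K^t$ up to constants of modulus one. For $t=1/2$ the constants are signs, and we call the sections {\em half-forms}. Two half-forms $s,s'$ have an equivariant product, the holomorphic $n$-form $ss'\varepsilon$.

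A change of $\varepsilon$ or of the metric of $X$ multiplies sections by a function whose modulus is bounded above and below. Hence being critical does not depend on these choices, and it is unaffected by finite \'etale covers.

\subsection{Necessary conditions}

\begin{prop}\label{nec}
Assume that $\tilde X$ is a bounded symmetric domain. Then $X$ is critical if and only if $\tilde X\cong\HH^n$.
\end{prop}

\begin{proof}
Use the Bergman metric, and let $k$ be the Bergman kernel on the diagonal. Then $H^0_{(2)}(K^t)$ is the space of holomorphic functions $f$ with $\int|f|^2k^{1-t}<\infty$, for Lebesgue measure. It is nonzero if and only if the same holds for each irreducible factor. For an irreducible domain of genus $p$ the condition is $t>1-1/p$ (see \cite{FK}). The disk has $p=2$, and all other irreducible domains have $p\ge3$.
\end{proof}

\begin{prop}\label{index}
Let $X$ be an aspherical surface. If $\sigma(X)<0$, or if $\sigma(X)=0$ and $K_X^2>0$, then $X$ is critical.
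\end{prop}

\begin{proof}
We apply the $L^2$ index theorem for projective actions (\cite[\S2.3]{Gr}, \cite[Ch.~8]{BaK}). The Dolbeault operator of $K^t$ on $\tilde X$ has index
\[ \int_X \mathrm{td}(X)\,e^{t\,c_1(K_X)}=\chi(X)+\frac{t(t-1)}2K_X^2
=\frac12\Big(t-\frac12\Big)^2K_X^2-\frac{\sigma(X)}8 .\]
This is positive for all $t\neq1/2$ close to $1/2$. So there is a nonzero $L^2$ harmonic form with values in $K^t$, of type $(0,0)$ or $(0,2)$. In the second case the Hodge star turns it into an element of $H^0_{(2)}(K^{1-t})$.
\end{proof}

\subsection{Two rigidity theorems}
We call a closed locally symmetric space irreducible if none of its finite covers is a Riemannian product. A nonzero Euler number excludes a Euclidean de Rham factor, so rank rigidity takes the following form.

\begin{teo}[\cite{Ba85}, \cite{BS}, \cite{Eb}]\label{rank}
A closed nonpositively curved manifold with nonzero Euler number has a finite cover which is a product of rank one manifolds of dimension $\ge2$ and of irreducible locally symmetric spaces of noncompact type.
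\end{teo}

\begin{teo}[Strong rigidity]\label{strong}
Let $X$ be a compact K\"ahler manifold homotopy equivalent to a product $\prod Z_j$ of closed irreducible locally symmetric spaces of noncompact type. Then $\tilde X$ is a bounded symmetric domain.
\end{teo}

We recall how this statement is assembled from the literature, passing to finite covers when needed. The harmonic maps $X\to Z_j$ homotopic to the projections are surjective. If $\dim_\R Z_j>2$, then $Z_j$ is locally Hermitian by Carlson--Toledo \cite{CT}. Moreover the map is holomorphic for a suitable invariant complex structure, by Siu \cite{Siu} and, for irreducible quotients of polydisks, by Jost--Yau \cite{JY} and Mok \cite{Mok}. If $\dim_\R Z_j=2$, the surjection $\Ga\to\pi_1(Z_j)$ has finitely generated kernel, so it is induced by a holomorphic map onto a curve of the same genus \cite{Cat}. We obtain a holomorphic homotopy equivalence $X\to\prod Z_j$. It is finite because the K\"ahler class of $X$ is a pull back, and it has degree one. Hence it is an isomorphism.

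\section{Densities of half-forms}\label{densities}

In Sections \ref{densities}--\ref{proofgap} we take $X,M,N$ as in Theorem \ref{gap} and assume, for a contradiction, that $X$ is critical.

Write $\Ga=G\times\Lambda$ with $G=\pi_1(M)$ and $\Lambda=\pi_1(N)$. Let $Y=\tilde M$, and let $\bar Y=Y\cup\partial Y$ be its visual compactification; $\Ga$ acts on $\bar Y$ through $G$. Fix a point $o\in Y$, to be specified in Section \ref{geometry}, and put $V=Go$. Choose $D$ such that the balls $B(v,D)$, $v\in V$, cover $Y$. Fix a metric on $N$ and a compact set $\sF\subset\tilde N$ whose translates cover $\tilde N$. Finally, let
\[ g\colon Y\times\tilde N\to\tilde X \]
be an equivariant lift of a smooth homotopy equivalence.

\subsection{Construction of a density}
Let $\Xi$ be the set of pairs $\xi=(s,z)$, where $s$ is a nonzero half-form and $z\in\bar Y$. Half-forms carry the topology of locally uniform convergence. A function $F$ of $(s,z)$ is called {\em quadratic} if $F(cs,z)=|c|^2F(s,z)$ for all $c\in\C^*$.

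\begin{lem}\label{density}
There is a Borel probability measure $\mu$ on $\Xi$, carried by a locally uniformly bounded set of half-forms, such that
\begin{equation}\label{inv}
\int F(\ga s,\ga z)\,d\mu=\int F(s,z)\,d\mu
\end{equation}
for all $\ga\in\Ga$ and all quadratic Borel functions $F\ge0$.
\end{lem}

\begin{proof}
Take $s_k\in H^0_{(2)}(K^{t_k})$ of norm one, with $t_k\in[0,1]$ and $t_k\to1/2$. By the mean value inequality, $\sum_\ga|\ga s_k|^2\le C$ on $\tilde X$. Choose a continuous integrable function $\rho>0$ on $\tilde X$ and put $\|s\|_\rho^2=\int|s|^2\rho$. The measures
\[ \mu_k=\sum_{\ga\in\Ga}\|\ga s_k\|_\rho^2\;\delta_{(\ga s_k/\|\ga s_k\|_\rho,\ \ga o)} \]
have bounded mass. They are carried by $\mathcal C\times\bar Y$, where $\mathcal C$ is the set of holomorphic sections of the bundles $K^t$, $0\le t\le1$, with $\|s\|_\rho\le1$. This set is compact in $C^0(\tilde X)$. Let $\mu$ be a weak limit of a subsequence. It is carried by half-forms.

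For quadratic $F$ we have $\int F\,d\mu_k=\sum_\ga F(\ga s_k,\ga o)$. So $\mu_k$ satisfies \eqref{inv} for the action with parameter $t_k$. In the limit, $\mu$ satisfies \eqref{inv} for all continuous quadratic $F$ on $C^0(\tilde X)\times\bar Y$.

Let $q(s)$ be the integral of $|s|^2$ over a fundamental domain of $\Ga$. Then $\int q\,d\mu=1$, and $q>0$ on nonzero half-forms. Apply \eqref{inv} to $F=qF_0$, where $F_0$ is bounded and continuous on $(\{q>0\}/\C^*)\times\bar Y$. The two sides are the integrals of $F_0$ against two finite measures, which must therefore coincide. This gives \eqref{inv} for Borel functions. It remains to discard the set $\{s=0\}$ and normalize.
\end{proof}

When we speak of the measure of a subset of $\bar Y$ we mean the image of $\mu$. Taking $F=q(s)\one_A(z)$ in \eqref{inv} shows that $G$ preserves the null sets of $\bar Y$.

We consider two independent points $\xi=(s,z)$ and $\xi'=(s',z')$, and write $\E$ for the integral with respect to $\mu\times\mu$. A prime indicates that a function of $\xi$ is evaluated at $\xi'$. For $v\in V$ set
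\[ u(v)=\sup\{\,|s(g(y,p))| : d(y,v)\le D,\ p\in\sF\,\}. \]
The number $\E\,u(v)^2$ is finite and independent of $v$.

Let $F(v,w,\xi,\xi')\ge0$, with $v,w\in V$, be $G$-invariant and quadratic in each of $\xi,\xi'$. Applying \eqref{inv} term by term gives the {\em mass transport principle}
\begin{equation}\label{mtp}
\E\sum_{v\in V}F(v,o,\xi,\xi')=\E\sum_{w\in V}F(o,w,\xi,\xi').
\end{equation}
The same formula holds for quadratic functions of $\xi$ alone.

\subsection{A nonzero cup product}
We shall work with families $\omega$ of differential forms on $Y\times\tilde N$, depending measurably on $(\xi,\xi')$. For $y\in Y$ put
\[ |\omega|(y)=\sup_{p\in\sF}|\omega(y,p)|,\qquad \hat\omega(y)=\sup_{B(y,D)}|\omega| .\]
Suppose that $\omega$ has top degree and is quadratic in $\xi$ and in $\xi'$. If the family is $\Ga$-equivariant, respectively $\Lambda$-equivariant, then by \eqref{inv} the form $\E\,\omega$ descends, and we set
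\[ \langle\omega\rangle=\int_{M\times N}\E\,\omega,\qquad\text{respectively}\qquad [\omega]=\int_{Y\times N}\E\,\omega .\]
The two integrals are related by unfolding: $\langle\sum_{\ga\in G}\ga_*\omega\rangle=[\omega]$.

Stokes' theorem gives $\langle d\eta\rangle=0$ if $\E\int(|\eta|+|d\eta|)$ is finite over $B(o,D)$. Since $Y$ is complete, it gives $[d\eta]=0$ if the same integral is finite over $Y$. For this it is enough that $\eta$ and its distributional differential be continuous.

Our basic family is
\[ \alpha=g^*(ss'\varepsilon). \]
It consists of closed $n$-forms, it is $\Ga$-equivariant, and
\begin{equation}\label{alpha}
\hat\alpha(v)\le C\,u(v)\,u'(v).
\end{equation}

Let $\sH$ be the Hilbert space of square integrable functions on $\Xi\times\Xi$ which satisfy $F(cs,z,c's',z')=cc'F(s,z,s',z')$. By \eqref{inv} it is a unitary representation of $\Ga$, since the signs of \S\ref{powers} cancel. Thus $\alpha$ is a smooth closed form on $M\times N$ with values in the flat bundle defined by $\sH$.

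\begin{df}
A {\bf test form} is the complex conjugate of a harmonic $\sH$-valued $n$-form on $M\times N$ which has pure bidegree $(k,n-k)$ with $k\ge2$. Here $k$ is the degree along $M$.
\end{df}

By local elliptic estimates, a test form $\psi$ is represented by an equivariant family of smooth closed and coclosed forms, with $\E\,\hat\psi(o)^2<\infty$.

\begin{prop}\label{nonzero}
Let $\Omega\subset\bar Y\times\bar Y$ be a $G$-invariant Borel set of positive measure. Then there is a test form $\psi$, vanishing for $(z,z')\notin\Omega$, such that $\langle\alpha\wedge\psi\rangle\ne0$.
\end{prop}

\begin{proof}
The form $i^{n^2}\,\E\,(\one_\Omega|ss'|^2)\,\varepsilon\wedge\bar\varepsilon$ descends to $X$, where it is nonnegative and not identically zero. A homotopy equivalence has degree $\pm1$, so $\langle\one_\Omega\,\alpha\wedge\bar\alpha\rangle\ne0$.

The form $\one_\Omega\alpha$ takes values in the subrepresentation $\one_\Omega\sH$. It is the sum of a harmonic form $\alpha_0$ and an $L^2$ limit of exact forms. Hence $\langle\alpha_0\wedge\bar\alpha_0\rangle\ne0$. For the product metric, the components $\alpha_0^k$ of $\alpha_0$ of degree $k$ along $M$ are harmonic. With $m=\dim M$ we get $\langle\alpha_0^{m-k}\wedge\bar\alpha_0^k\rangle\ne0$ for some $k$.

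Conjugation allows us to exchange $k$ and $m-k$. Since $m\ge3$, we may therefore assume $k\ge2$. Take $\psi=\bar\alpha_0^k$.
\end{proof}

\section{Geodesics in manifolds of rank one}\label{geometry}

We use the following results of Ballmann (\cite{Ba82}, \cite[III.3]{Ba95}; for (B4) see also \cite[Thm.~1.1]{Ham}).

\begin{itemize}
\item[(B1)] Some $\ga_0\in G$ translates a geodesic $a\colon\R\to Y$ which has no nonzero perpendicular parallel Jacobi field. We put $o=a(0)$ and $a^\pm=a(\pm\infty)$, and let $\ga_0$ translate towards $a^+$.
\item[(B2)] If $x_j\to a^-$ and $y_j\to a^+$ in $\bar Y$, then for large $j$ there are geodesics from $x_j$ to $y_j$, and any such geodesics converge to $a$.
\item[(B3)] As $j\to\infty$, $\ga_0^{\pm j}$ converges to $a^\pm$ uniformly on compact subsets of $\bar Y\setminus\{a^\mp\}$.
\item[(B4)] Every orbit of $G$ in $\partial Y$ is dense.
\end{itemize}

For $z\in\partial Y$, let $\phi^z_t(x)$ be the point at distance $t$ from $x$ on the ray $[x,z)$. This is the downward gradient flow of a Busemann function. It is of class $C^1$, and each $\phi_t^z$, $t\geq 0$, is $1$-Lipschitz.

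\subsection{Weighted length}
The norm of a Jacobi field in $Y$ is a convex function. Near $a$ it is strictly convex, in the following sense. There are $T_0\ge1$, $c>0$ and a neighbourhood $\sK$ of $\pm\dot a(\R)$ in the unit tangent bundle, invariant under $G$ and under change of sign, such that
\begin{equation}\label{convex}
|J(-T_0)|+|J(T_0)|-2|J(0)|\ge c\,(|J(0)|+|J'(0)|)
\end{equation}
for every perpendicular Jacobi field $J$ along a geodesic with initial vector in $\sK$.

To see this, use (B1) and periodicity to choose $T_0$ so that no segment of $a$ of length $2T_0$ has a nonzero perpendicular parallel Jacobi field. Suppose that the left side vanishes for some $J\neq0$ along such a segment. Then $h=|J|$ is affine, and positive in the interior. Writing $J=hW$ we get
\[ 0=hh''=h^2\big(|W'|^2-\langle R(W,\dot a)\dot a,W\rangle\big). \]
So $W$ is a parallel Jacobi field, a contradiction. Now \eqref{convex} follows by compactness.

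A {\em weight} is a smooth function $\lambda$ on the unit tangent bundle with values in $[0,1]$, invariant under $G$ and under change of sign, supported in $\sK$, and equal to $1$ near $\dot a(\R)$. Given a weight, we define
\[ \ell(x,y)=\int_{[x,y]}\lambda\in[0,\infty]\qquad(x\in Y,\ y\in\bar Y). \]

\begin{lem}\label{length}
There are constants $C,\kappa>0$ with the following properties.
\begin{enumerate}
\item The function $\ell$ is Lipschitz on $Y\times Y$. Consequently $\ell(x,z)\le\ell(x',z)+C\,d(x,x')$ for $z\in\partial Y$.
\item Let $J$ be a perpendicular Jacobi field along $[x,y]$, parametrized by $[0,r]$. If $|J|$ is nondecreasing, then $|J(0)|\le Ce^{-\kappa\ell(x,y)}|J(r)|$.
\item If $J(0)=0$, then $r\,|J'(0)|\le Ce^{-\kappa\ell(x,y)}|J(r)|$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $h=|J|$. Call $t\in[T_0,r-T_0]$ {\em good} if the tangent vector at time $t$ lies in $\sK$.

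(1) Keep $x$ fixed and move $y$ with unit speed. The derivative of $\ell(x,y)$ is at most $1+C\int(|J|+|J'|)$ in absolute value. Here $J$ is perpendicular, $J(0)=0$, $h\le1$, and the integral is over the times at which the tangent vector is in $\sK$. By \eqref{convex} and convexity, the good times contribute at most
\[ \frac1c\int_{T_0}^{r-T_0}\big(h(t-T_0)+h(t+T_0)-2h(t)\big)\,dt\le\frac{2T_0}c .\]
The Jacobi equation gives $|J'|\le C(1+1/r)$, so the times within $T_0$ of the ends also contribute a bounded amount. The assertion on $z$ follows by comparing $[x,\phi_t^zx]$ with $[x',\phi_t^zx']$.

(2) At a good time, \eqref{convex} and monotonicity give $h(t+T_0)\ge(1+c)h(t)$. There are at least $\ell(x,y)/2T_0-1$ good times at mutual distance $\ge T_0$, and the claim follows.

(3) The function $h(t)/t$ is nondecreasing, with limit $|J'(0)|$ at $0$. At good times larger than a fixed constant, it grows by a factor at least $1+c/2$ on $[t,t+T_0]$. We conclude as in (2).
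\end{proof}

\subsection{Gates}
Fix a smooth function $\tau\colon Y\to[0,1]$ such that, outside $B(o,1)$, the value $\tau(x)$ depends only on the direction of $[o,x]$ at $o$. We require $\tau=1$ for directions near $\dot a(0)$, and $\tau=0$ for directions near $-\dot a(0)$. Lemma \ref{length}(3) gives
\begin{equation}\label{dtau}
|d\tau|(x)\le C\,\frac{e^{-\kappa\ell(o,x)}}{1+d(o,x)} .
\end{equation}
Let $Q^+$ and $Q^-$ be the closed $D$-neighbourhoods of $\{\tau<1\}$ and $\{\tau>0\}$ respectively. They cover $Y$, and the closure of $Q^\pm$ in $\bar Y$ does not contain $a^\pm$. Choose $\epsilon_0\in(0,1]$ such that distinct points of $V$ are at distance at least $3\epsilon_0$.

\begin{lem}\label{picture}
For each weight $\lambda$ there are $R_0>0$ and disjoint open neighbourhoods $U^\pm\subset\partial Y$ of $a^\pm$ with the following properties.
\begin{enumerate}
\item Each pair in $\sU=(U^+\times U^-)\cup(U^-\times U^+)$ is joined by a unique geodesic line $L$. Moreover $d(o,L)\le\epsilon_0$ and $\int_{L\cap B(o,2)}\lambda\ge1$.
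\item If $x\in Q^\pm$ and $z\in U^\pm$, with the same sign, then $\int_{[x,z)\cap B(o,R_0)}\lambda\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
By (B2) there are disjoint neighbourhoods $O^\pm\subset\bar Y$ of $a^\pm$ such that geodesics from $O^-$ to $O^+$ exist, and all satisfy the two inequalities in (1). Two distinct lines with the same ends would bound a flat strip, which \eqref{convex} forbids. By (B3) there is $j$ with $\ga_0^{\mp j}Q^\pm\subset O^\mp$. Take $U^\pm\subset O^\pm\cap\ga_0^{\pm j}O^\pm$ and $R_0=d(o,\ga_0^jo)+2$.
\end{proof}

We call $w\in V$ a {\em gate} of $(x,z)\in Y\times\partial Y$ if
\[ \int_{[x,z)\cap B(w,R_0)}\lambda\ge1 .\]
Let $V(w,z)$ be the set of $v\in V$ such that $w$ is a gate of $(v,z)$. The next lemma connects the geometry with the density.

\begin{lem}\label{gates}
Assume that $z\in\partial Y$ almost surely, and define $S_w\geq 0$ by
\[ S_w^2=\sum_{v\in V(w,z)}e^{-\kappa\ell(v,w)}\,u(v)^2 .\]
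Then $\E\,S_w^2$ is finite and independent of $w$. Moreover
\[ \E\Big(e^{-\ell(o,z)}\sum_{v\in V(o,z)}u(v)^2\Big)<\infty .\]
\end{lem}

\begin{proof}
Independence of $w$ follows from \eqref{inv}. By \eqref{mtp} it suffices to bound $\sum e^{-\kappa\ell(o,w)}$ and $\sum e^{-\ell(w,z)}$ uniformly in $z$, where $w$ runs over the gates of $(o,z)$.

Let $f(t)$ be the value of $\lambda$ at time $t$ on $[o,z)$. If $\phi_t^zo\in B(w,R_0)$, then by Lemma \ref{length}(1) the quantities $\ell(o,w)$ and $\ell(w,z)$ agree with $\int_0^tf$ and $\int_t^\infty f$ up to a bounded error. Each point lies in a bounded number of the balls $B(w,R_0)$. Hence the two sums are at most
\[ C\int_0^\infty f(t)\,e^{-\kappa\int_0^tf}\,dt\le \frac C\kappa\qquad\text{and}\qquad C\int_0^\infty f(t)\,e^{-\int_t^\infty f}\,dt\le C. \qedhere\]
\end{proof}

\section{Proof of Theorem \ref{gap}}\label{proofgap}

One of the following cases occurs.
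\begin{itemize}
\item[(a)] The set $Y\subset\bar Y$ has positive measure.
\item[(b)] The set $Y$ is null, and for some weight $\{z\in\partial Y:\ell(o,z)<\infty\}$ has positive measure.
\item[(c)] The set $Y$ is null, and for every weight $\ell(o,z)=\infty$ almost surely.
\end{itemize}
In each case we contradict Proposition \ref{nonzero}. The first two cases share two preparatory remarks.

First, let $P$ be the homotopy operator of the radial contraction of $Y$ to $o$. It acts on forms on $Y$ and on $Y\times\tilde N$. On forms of positive degree along $Y$ we have $dP+Pd=\mathrm{id}$. Since the contraction is $1$-Lipschitz,
\begin{equation}\label{P}
|P\omega|(x)\le C\,d(o,x)\sup_{[o,x]}|\omega| .
\end{equation}

Second, suppose that $A,A'\subset\bar Y$ have positive measure, and that the function
\[ \nu(z,z')=\#\{\ga\in G:(z,z')\in\ga A\times\ga A'\} \]
is bounded. Apply Proposition \ref{nonzero} to $\Omega=\{\nu>0\}$, and divide the resulting form by $\nu$. Unfolding and \eqref{mtp} show that the new test form $\psi$ satisfies
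\begin{equation}\label{unfold}
[\one_{A\times A'}\,\alpha\wedge\psi]\ne0,\qquad \E\,\big(\one_{A\times A'}\|\hat\psi\|^2\big)=\E\,\big(\nu\,\hat\psi(o)^2\big)<\infty ,
\end{equation}
where $\|\cdot\|$ is the norm of $\ell^2(V)$. In cases (a) and (b), once $A$ and $A'$ are chosen, we restrict all integrals to $z\in A$, $z'\in A'$ and omit the indicator functions.

\subsection*{(a) Mass in the interior}
By construction the measure on $Y$ is carried by $V$, so $A=A'=\{o\}$ has positive measure. Here $\nu\le1$. By \eqref{mtp}, $\|u\|^2$ is integrable over $\{z=o\}$. By independence $\|u\|\,\|u'\|$ is square integrable, so $\|u\|\,\|u'\|\,\|\hat\psi\|$ is integrable.

Let $c_r$ be a cutoff function equal to $1$ on $B(o,r)$, supported in $B(o,2r)$, with $|dc_r|\le C/r$. Since $\psi=dP\psi$, Stokes' theorem, \eqref{alpha} and \eqref{P} give
\[ \big|[c_r\,\alpha\wedge\psi]\big|=\big|[dc_r\wedge\alpha\wedge P\psi]\big|\le C\,\E\Big(\|\hat\psi\|\sum_{d(o,v)\ge r-D}u(v)u'(v)\Big).\]
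The right side tends to $0$ as $r\to\infty$. This contradicts \eqref{unfold}.

\subsection*{(b) Rays of finite weighted length}
Fix a weight as in (b). The set $\{\ell(o,z)<\infty\}$ is $G$-invariant by Lemma \ref{length}(1). The restriction of the measure to this set has $G$-invariant support, which is all of $\partial Y$ by (B4). So for large $j$ the sets
\[ A=\{z\in U^+:\ell(o,z)\le j\},\qquad A'=\{z\in U^-:\ell(o,z)\le j\} \]
have positive measure.

If $(z,z')\in\ga A\times\ga A'$, the line $L$ joining $z$ and $z'$ satisfies $\int_L\lambda\le2j+C$ and $\int_{L\cap B(\ga o,2)}\lambda\ge1$. Hence $\nu$ is bounded, and we get $\psi$ as in \eqref{unfold}. Lemmas \ref{picture}(2) and \ref{gates} give
\begin{equation}\label{half}
\E\sum_{v\in Q^+}u(v)^2<\infty,\qquad \E\sum_{v\in Q^-}u'(v)^2<\infty .
\end{equation}
Recall that $\E\,u(v)^2\le C$ for every $v$. By \eqref{alpha} and independence we deduce
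\begin{equation}\label{summable}
\E\,\|\hat\alpha\|^2<\infty,\qquad \E\Big(\sum_{v\in Q^+\cap Q^-}\hat\alpha(v)\Big)^2<\infty .
\end{equation}

\smallskip
{\em Step 1: separation of variables.}
The form $\psi$ is closed, coclosed and of pure bidegree. So it is closed and coclosed along $Y$, and closed along $\tilde N$. By \eqref{unfold} it is square integrable along $Y$. Expand it as $\sum f_i\wedge\omega_i$, where $(f_i)$ is a fixed orthonormal basis of the $L^2$ harmonic $k$-forms on $Y$. The $\omega_i$ are $\Lambda$-equivariant families of closed forms on $\tilde N$, bounded on $\sF$ by $C\|\hat\psi\|$. The series converges in the mean square over $Y\times N$.

By \eqref{unfold} and \eqref{summable}, some term $f\wedge\omega$ of the series satisfies
\begin{equation}\label{term}
[\alpha\wedge f\wedge\omega]\ne0 .
\end{equation}
Here $f$ does not depend on $(\xi,\xi')$, and $\hat f\in\ell^2(V)$ by elliptic estimates. The function $|\omega|=\sup_\sF|\omega|$ is square integrable.

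\smallskip
{\em Step 2: a homotopy invariant.}
Put $f_T=(\phi_T^z)^*f$ and
\[ I(T)=[\tau\,\alpha\wedge f_T\wedge\omega]+(-1)^n[d\tau\wedge\alpha\wedge Pf_T\wedge\omega]. \]
By \eqref{dtau} and \eqref{P} we have $|d\tau|\,|P\eta|\le C\sup|\eta|$ for any bounded form $\eta$. Together with \eqref{summable}, this shows that both integrals converge absolutely.

The homotopy formula gives $f-f_T=d\eta$, where $\eta$ has degree $k-1\ge1$ and $\|\hat\eta\|$ is bounded in terms of $T$ only. Then $Pf-Pf_T=\eta-dP\eta$, and therefore
\[ I(0)-I(T)=\pm[d(\tau\,\alpha\wedge\eta\wedge\omega)]\pm[d(d\tau\wedge\alpha\wedge P\eta\wedge\omega)] .\]
The two forms in parentheses and their differentials are integrable, by the same estimates. Hence $I(T)=I(0)$.

\smallskip
{\em Step 3: $I(T)\to0$ as $T\to\infty$.}
The forms $f_T$ are uniformly bounded. They tend to $0$ locally uniformly, because $f$ vanishes at infinity. So the second term of $I(T)$ tends to $0$ by dominated convergence.

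The first term is bounded by $C\,\Sigma_T(\hat f)$, where for a function $F\ge0$ on $V$ we set
\[ \Sigma_T(F)=\E\Big(|\omega|\sum_{v\in Q^-}\ \sum_{d(w,\phi^z_Tv)\le2D}u(v)\,u'(v)\,F(w)\Big).\]
For each $w\in V$, \eqref{mtp} gives
\[ \E\sum_{v:\ d(w,\phi^z_Tv)\le2D}u(v)^2\le C, \]
with $C$ independent of $T$ and $w$. Apply Cauchy--Schwarz first to the double sum, separating $u(v)F(w)$ from $u'(v)$, and then to $\E$. By independence we obtain
\[ \Sigma_T(F)\le C\,\|F\|\,\Big(\E\sum_{v\in Q^-}u'(v)^2\Big)^{1/2}. \]
If $F$ is supported in $B(o,r)$, the last sum may be restricted to $d(o,v)\ge T-r-2D$. Then $\Sigma_T(F)\to0$ by \eqref{half}. Such functions are dense in $\ell^2(V)$ and the bound is uniform in $T$, so $\Sigma_T(\hat f)\to0$.

\smallskip
We have proved that $I(0)=0$, that is,
\[ [\tau\,\alpha\wedge f\wedge\omega]+(-1)^n[d\tau\wedge\alpha\wedge Pf\wedge\omega]=0 .\]
The same argument with the flow towards $z'$ proves this identity with $1-\tau$ in place of $\tau$. The sum of the two identities contradicts \eqref{term}.

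\subsection*{(c) Recurrent rays}
Fix any weight and let $\Omega=G\cdot\sU$. This set has positive measure by (B4). Let $\psi$ be the test form given by Proposition \ref{nonzero}.

For $(z,z')\in\Omega$, let $L$ be the line from $z'$ to $z$, parametrized by arc length. Let $\pi\colon Y\to L$ be the orthogonal projection. Write $t(x)$ for the parameter of $\pi x$, and $r(x)=d(x,L)$.

\smallskip
{\em Step 1: cutting the line into pieces.}
Say that $w=\ga o$ {\em separates} $(z,z')$ if $\ga^{-1}(z,z')\in\sU$. In this case put $\tau_w=\tau\circ\ga^{-1}$ if $\ga^{-1}z\in U^+$, and $\tau_w=1-\tau\circ\ga^{-1}$ otherwise. By Lemma \ref{picture}(2), whenever $d(v,x)\le D$,
\begin{equation}\label{sides}
\begin{split}
\tau_w(x)<1&\ \Longrightarrow\ w\text{ is a gate of }(v,z),\\
\tau_w(x)>0&\ \Longrightarrow\ w\text{ is a gate of }(v,z').
\end{split}
\end{equation}

Put $R_1=2R_0+2$. If $\tau_w(x)<1$, the ray $[x,z)$ passes within $R_0+1$ of $\pi w$. With $b_z$ the Busemann function of $z$, we get
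\[ d(x,L(t))\ge b_z(x)-b_z(L(t))\ge d(x,\pi w)-R_1+t-t(w), \]
and hence $t(x)\le t(w)+R_1$. The same reasoning applies to $z'$, so that
\begin{equation}\label{slab}
\tau_w(x)=1\ \text{ if } t(x)>t(w)+R_1,\qquad \tau_w(x)=0\ \text{ if } t(x)<t(w)-R_1 .
\end{equation}

The parameters $t(w)$ of distinct separating points differ by at least $\epsilon_0$. Apply hypothesis (c) to a sequence of weights whose supports shrink to the orbit of $\pm\dot a(\R)$. It shows that, almost surely, both ends of $L$ accumulate on the closed geodesic defined by $a$, with one of its two orientations, in the unit tangent bundle of $M$. So the separating points form a sequence $(w_i)_{i\in\Z}$, ordered by $t$ and well defined up to a shift of the index. For $R>0$ put
\[ \vartheta_R=\sum_{i:\ d(w_i,w_{i+1})\le R}(\tau_{w_i}-\tau_{w_{i+1}}). \]
This is an equivariant family of smooth functions on $Y$. By \eqref{slab} the number of nonzero terms is locally uniformly bounded. Hence $\vartheta_R$ and $d\vartheta_R$ are bounded independently of $R$, and $\vartheta_R\to1$ pointwise as $R\to\infty$. Moreover
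\[ d\vartheta_R=\sum_{w\text{ separating}}\delta_w(R)\,d\tau_w , \]
where $\delta_w(R)\in\{0,\pm1\}$ vanishes as soon as both neighbours of $w$ are within distance $R$ of it.

\smallskip
{\em Step 2: flowing towards the line.}
Let $\Phi_T$ be the flow of the smooth vector field $-\tanh(r)\nabla r$. It moves $x$ along $[x,\pi x]$ to the distance $r_T$ from $L$ given by $\sinh r_T=e^{-T}\sinh r$. In particular $|r_T-\max(r-T,0)|\le1$. As $T\to\infty$, $\Phi_T$ converges to $\pi$ in the $C^1$ topology on compact sets.

The differential of $\Phi_T$ preserves the splitting into the radial direction and its orthogonal complement. In the radial direction it has norm $\tanh r_T/\tanh r\le1$. A perpendicular vector is the value $J(r)$ of the Jacobi field of a variation through geodesics orthogonal to $L$, and it is sent to $J(r_T)$. Since $L$ is totally geodesic, $\langle J(0),J'(0)\rangle=0$, so $|J|$ is nondecreasing. The form $\psi$ has degree at least $2$ along $Y$, and therefore Lemma \ref{length}(2) yields
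\begin{equation}\label{contract}
|\Phi_T^*\psi|(x)\le C\,e^{-\kappa\ell(x,\Phi_Tx)}\,|\psi|(\Phi_Tx).
\end{equation}

The homotopy formula gives $\psi-\Phi_T^*\psi=d\beta_T$, with $\beta_T$ equivariant and
\begin{equation}\label{beta}
|\beta_T|(x)\le C\,\min(r(x),T)\sup_{[x,\Phi_Tx]}|\psi| .
\end{equation}
For fixed $T$ we have $\E\,\hat\beta_T(o)^2<\infty$. So Stokes' theorem applies, and
\begin{equation}\label{main}
\langle\vartheta_R\,\alpha\wedge\psi\rangle=\langle\vartheta_R\,\alpha\wedge\Phi_T^*\psi\rangle\pm\langle d\vartheta_R\wedge\alpha\wedge\beta_T\rangle .
\end{equation}

\smallskip
{\em Step 3: the last term of \eqref{main} tends to $0$ as $R\to\infty$, uniformly in $T$.}
By unfolding, this term is $\pm[\one_\sU\,\delta_o(R)\,d\tau_o\wedge\alpha\wedge\beta_T]$. For $(z,z')\in\sU$ define $\Psi\geq 0$ by
\[ \Psi^2=\sum_{v:\ |t(v)-t(o)|\le R_1+D}\hat\psi(v)^2 .\]
The number of separating points $w$ with $|t(w)-t(o)|\le R_1+D$ is bounded. So \eqref{mtp} gives $\E\,(\one_\sU\Psi^2)\le C\,\E\,\hat\psi(o)^2<\infty$.

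If $d\tau_o(x)\ne0$, then $0<\tau_o(x)<1$. By \eqref{slab} and \eqref{beta} we then have $|\beta_T|(x)\le C(1+d(o,x))\Psi$. By \eqref{sides}, the points of $V$ within $D$ of $x$ belong to $V(o,z)\cap V(o,z')$. Using \eqref{dtau}, \eqref{alpha} and Cauchy--Schwarz we obtain
\[ |\langle d\vartheta_R\wedge\alpha\wedge\beta_T\rangle|\le C\,\E\,\big(\one_\sU\,|\delta_o(R)|\,\Psi\,S_o\,S'_o\big). \]
By Lemma \ref{gates} and independence, $S_oS_o'$ is square integrable. The claim follows by dominated convergence.

\smallskip
{\em Step 4: for fixed $R$, $\langle\vartheta_R\,\alpha\wedge\Phi_T^*\psi\rangle\to0$ as $T\to\infty$.}
In this step constants may depend on $R$, but not on $T$. Suppose that $d(w_i,w_{i+1})\le R$ and $\tau_{w_i}(x)\ne\tau_{w_{i+1}}(x)$. By \eqref{sides}, for $d(v,x)\le D$, one of the two points is a gate of $(v,z)$ and the other is a gate of $(v,z')$. By \eqref{slab}, $\pi x$ is at bounded distance from both points. We split the integral according to the size of $r(x)$.

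Consider first the region $r(x)\le T$. We unfold, so that $w_i=o$. Then $\Phi_Tx$ lies in a fixed ball $B(o,R_2)$. By \eqref{contract} and Lemma \ref{length}(1), the integrand is at most
\[ C\,e^{-\kappa\ell(o,x)}\,|\alpha|(x)\sup_{B(o,R_2)}|\psi| \]
on the set where $\tau_{w_i}\ne\tau_{w_{i+1}}$, and it vanishes elsewhere. This majorant does not depend on $T$, and its integral is at most
\[ C\,\E\Big(\sup_{B(o,R_2)}|\psi|\ \sum_{d(o,w)\le R}S_w\ \sum_{d(o,w)\le R}S'_w\Big)<\infty .\]
Since $\Phi_T^*\psi\to\pi^*\psi=0$ pointwise, this part tends to $0$.

Now consider the region $r(x)>T$. Here we integrate over a fundamental domain of $G$ contained in $B(o,D)$. If $\vartheta_R(x)\ne0$, both rays $[x,z)$ and $[x,z')$ pass at bounded distance from $\pi x$. By convexity of the distance, $\Phi_Tx$ is then at bounded distance from both $\phi_T^zo$ and $\phi_T^{z'}o$. For a sufficiently large constant $R_3$ put
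\[ j(v,w,z)=\begin{cases}e^{-\kappa\ell(v,w)/2}&\text{if } d(w,\phi^z_Tv)\le R_3,\\ 0&\text{otherwise.}\end{cases} \]
By \eqref{contract} and \eqref{mtp}, this part of the integral is at most a constant times
\begin{multline*}
\E\sum_w u(o)\,u'(o)\,j(o,w,z)\,j(o,w,z')\,\hat\psi(w)\\
=\E\Big(\hat\psi(o)\sum_v u(v)\,j(v,o,z)\;u'(v)\,j(v,o,z')\Big).
\end{multline*}
By Cauchy--Schwarz, independence and \eqref{mtp} again, this is at most
\[ C\,\E\sum_vu(v)^2j(v,o,z)^2=C\,\E\Big(u(o)^2\sum_wj(o,w,z)^2\Big)\le C\,\E\big(u(o)^2e^{-\kappa\ell(o,\phi_T^zo)}\big).\]
The last expression tends to $0$, because $\ell(o,z)=\infty$ almost surely.

\smallskip
Let $T\to\infty$ and then $R\to\infty$ in \eqref{main}. We get $\langle\alpha\wedge\psi\rangle=0$, contrary to the choice of $\psi$. This completes the proof of Theorem \ref{gap}. \qed

\section{K\"ahler manifolds whose universal cover is the polydisk}

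\begin{lem}\label{symmetric}
Let $X$ be a critical compact complex manifold of nonpositive type with $e(X)\ne0$. Then a finite \'etale cover of $X$ is homotopy equivalent to a product of irreducible locally symmetric spaces of noncompact type, each of which has real dimension $2$ or rank at least $2$.
\end{lem}

\begin{proof}
Pass to the finite cover given by Theorem \ref{rank}; the corresponding cover of $X$ is still critical. By Theorem \ref{gap}, every factor of rank one has dimension $2$. Such a factor has negative Euler number, so it admits a hyperbolic metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polydisk}]
A compact quotient of $\HH^n$ is nonpositively curved and has nonzero Euler number. It is critical by Proposition \ref{nec}.

Conversely, assume (1) and (2). By Lemma \ref{symmetric} and Theorem \ref{strong}, $\tilde X$ is a bounded symmetric domain. By Proposition \ref{nec} it is the polydisk.
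\end{proof}

\section{Surfaces whose universal cover is a product of curves}

By the Enriques--Kodaira classification (see \cite[\S2]{ADL}), an aspherical compact complex surface is of one of the following kinds:
\begin{enumerate}
\item[(i)] $e(X)=\sigma(X)=0$, and $\tilde X$ is $\C^2$ or $\C\times\HH$;
\item[(ii)] $X$ is minimal of general type, so that $K_X^2>0$ and $e(X)>0$;
\item[(iii)] $X$ is of class VII, with $e(X)=-\sigma(X)>0$.
\end{enumerate}
In case (i), $X$ is an Inoue surface or is finitely covered by a torus or by an elliptic bundle. So a subgroup of finite index in $\Ga$ has a nontrivial normal abelian subgroup.

\begin{proof}[Proof of Theorems \ref{surfaces} and \ref{bidisk}]
Let $X$ be of nonpositive type. In case (i) we have $K_X^2=8\chi(X)=0$, and $\tilde X$ is a product of curves.

Suppose that $X$ is of kind (ii) or (iii) and that $\sigma(X)\le0$. By Proposition \ref{index}, $X$ is critical, so Lemma \ref{symmetric} applies. The only symmetric space of noncompact type with real dimension at most $4$ and rank at least $2$ is $\HH\times\HH$. Thus a finite cover of $X$ is homotopy equivalent to a quotient of $\HH\times\HH$, and $\sigma(X)=0$. This excludes (iii), so $X$ is projective. Theorem \ref{polydisk} now gives $\tilde X\cong\HH\times\HH$.

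We have shown that $\sigma(X)\ge0$, and that $\tilde X$ is a product of curves when $\sigma(X)=0$. It is the bidisk if in addition $K_X^2>0$.

Conversely, a quotient of the bidisk is nonpositively curved, and has $K_X^2=8\chi(X)>0$ by Hirzebruch proportionality. Suppose finally that $X$ is of nonpositive type and that $\tilde X$ is a product with a factor $\C$. Then $X$ is not of general type \cite{KO}. Since (iii) has been excluded, $X$ is of kind (i), and $\sigma(X)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rankone}]
A nontrivial normal abelian subgroup in the fundamental group of a closed nonpositively curved manifold forces a Euclidean de Rham factor \cite{Eb83}. This is impossible for a $4$-manifold of rank one, so $X$ is of kind (ii) or (iii). If $\sigma(X)\le0$, then $X$ is critical by Proposition \ref{index}. This contradicts Theorem \ref{gap}, with $N$ a point.
\end{proof}

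\end{document}
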